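\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\bn}{\bar\nabla}

\begin{document}

\title{On the Gauss curvature flow in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the contraction problem for flows by powers of the Gauss curvature in an arbitrary Riemannian manifold. A closed strictly convex hypersurface shrinks to a point, remaining smooth and strictly convex, if and only if the domain it bounds carries a subsolution, that is, a function with strictly convex level sets. For powers greater than $1/(n+2)$ the point is round. No pinching, symmetry or sign of the ambient curvature is assumed. The results apply to every strictly convex domain in a Cartan-Hadamard manifold or in a manifold of nonnegative sectional curvature.
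\end{abstract}

\maketitle

\section{Introduction}

Let $(N,\bar g)$ be a smooth Riemannian manifold of dimension $n+1\geqslant3$. Let $\Omega_0\subset N$ be a compact connected domain whose boundary $M_0$ is nonempty, smooth and strictly convex, in the sense that its principal curvatures are positive. For $\alpha>0$ we study the flow
\begin{equation}\label{flow}
\partial_tX=-K^\alpha\nu,\qquad X(\cdot,0)=\mathrm{id}_{M_0},
\end{equation}
where $\nu$ is the outer unit normal and $K=\kappa_1\cdots\kappa_n$ is the Gauss curvature of $M_t=X(M_0,t)$. By a solution we mean a smooth family of embedded strictly convex hypersurfaces. There is a unique solution on a maximal interval $[0,T)$, see \cite{HP}, and the $M_t$ bound a decreasing family of connected domains $\Omega_t$. We say that the flow \emph{contracts to a point} if $T<\infty$ and $\Omega_T:=\bigcap_{t<T}\Omega_t$ is a single point.

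Firey \cite{Firey} introduced this flow as a model for the wearing of stones. In Euclidean space, contraction to a point was proved by Tso \cite{Tso} for $\alpha=1$ and by Chow \cite{Chow} for all $\alpha$. The point was shown to be round by Chow for $\alpha=1/n$ and by Andrews \cite{A99} for $n=2$, $\alpha=1$. Roundness for all $\alpha>1/(n+2)$ follows from the entropy estimates of Guan and Ni \cite{GN} and Andrews, Guan and Ni \cite{AGN}, combined with the classification of solitons by Brendle, Choi and Daskalopoulos \cite{BCD}. Chen and Huang \cite{CH} extended these results to the sphere and to hyperbolic space, using projections which carry geodesics to straight lines.

In a general ambient manifold, contraction theorems are known for other speeds. Huisken \cite{Huisken} treated the mean curvature flow, for hypersurfaces which are sufficiently convex in terms of the ambient curvature tensor and its derivative. Andrews \cite{A94} removed the dependence on the derivative by using speeds of harmonic mean type. As far as we know, the corresponding problem for \eqref{flow} has remained open in general ambient manifolds, even for Cartan-Hadamard manifolds of dimension three. The difficulty is circular. The ambient curvature enters the evolution equations multiplied by the radii $1/\kappa_i$, so Tso's bound for the speed requires a lower bound for the principal curvatures. The direct maximum principle for the least principal curvature, on the other hand, produces errors quadratic in the radii.

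Our approach is related to the theory of Monge-Amp\`ere type equations. If $M_t$ is locally the graph of a function $v$, then \eqref{flow} becomes
\begin{equation}\label{graph}
v_t=\Phi(x,v,Dv)\,\big(\det\{D^2v-A(x,v,Dv)\}\big)^\alpha
\end{equation}
with $\Phi>0$. In terms of the Christoffel symbols of $\bar g$,
\[
A_{ij}(x,v,p)\xi_i\xi_j=p_k\Gamma^k(\hat\xi,\hat\xi)-\Gamma^{n+1}(\hat\xi,\hat\xi),\qquad \hat\xi=(\xi,p\cdot\xi).
\]
This expression is affine in $p$ along directions orthogonal to $\xi$. Thus, for every metric, $A$ is regular in the sense of Trudinger and Wang \cite{TW}. For elliptic equations with regular $A$, Jiang, Trudinger and Yang \cite{JTY} showed that exponentiating a subsolution gives a barrier for the linearized operator, and that this barrier is all that the Pogorelov estimate needs.

By analogy, we call $\underline u\in C^\infty(\Omega_0)$ a \emph{subsolution} if, at every point of $\Omega_0$,
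\begin{equation}\label{sub}
\bn^2\underline u(\xi,\xi)>0\quad\text{whenever }\xi\neq0\text{ and }d\underline u(\xi)=0.
\end{equation}
Its regular level sets are strictly convex, and, run slowly enough, they move with speed less than $K^\alpha$. No boundary condition is imposed. Every function with positive definite Hessian is a subsolution.

Our first result is a convexity estimate which holds up to the final time.

\begin{theorem}\label{Th1}
Let $\alpha>0$ and suppose that $\Omega_0$ carries a subsolution $\underline u$. Then the principal curvatures of $M_t$ satisfy
\begin{equation}\label{main}
\kappa_i\geqslant c_0>0,\qquad 0\leqslant t<T,
\end{equation}
where $c_0$ depends only on $n$, $\alpha$, $\underline u$, the metric on $\Omega_0$ and the least principal curvature of $M_0$.
\end{theorem}

This leads to a necessary and sufficient condition for contraction.

\begin{theorem}\label{Th2}
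The following are equivalent.
\begin{itemize}
\item[(i)] $\Omega_0$ carries a subsolution.
\item[(ii)] The flow \eqref{flow} contracts to a point for every $\alpha>0$.
\item[(iii)] The flow \eqref{flow} contracts to a point for some $\alpha>0$.
\end{itemize}
\end{theorem}

The final shape is then the same as in Euclidean space. Put
\[
\beta=n\alpha+1,\qquad \rho(t)=\big(\beta(T-t)\big)^{1/\beta}.
\]

\begin{theorem}\label{Th3}
Suppose that $\Omega_0$ carries a subsolution and that $\alpha>1/(n+2)$. Let $x_*$ be the limit point. Then $\rho(t)^{-1}\exp_{x_*}^{-1}(M_t)$ converges smoothly to the unit sphere of $T_{x_*}N$ as $t\to T$.
\end{theorem}

The range of $\alpha$ is sharp, because Euclidean ellipsoids shrink homothetically when $\alpha=1/(n+2)$.

Section 2 contains the barrier and the proof of Theorem \ref{Th1}. The new step is to estimate the products $\kappa_{m+1}\cdots\kappa_n$ of the smallest curvatures one after another, each estimate making the error terms in the next one linear in the radii. In Section 3 we bound the speed and prove Theorem \ref{Th2}. In Section 4 we prove Theorem \ref{Th3} and give curvature conditions under which a subsolution exists.

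\section{Convexity estimates}

Let $g$, $h$ and $\nabla$ be the metric, second fundamental form and connection of $M_t$. Order the principal curvatures as $\kappa_1\geqslant\dots\geqslant\kappa_n>0$, and write
\[
S=K^\alpha,\quad F=\log K,\quad \{F^{ij}\}=\{h_{ij}\}^{-1},\quad H=\sum_i\kappa_i,\quad \cT=\sum_i\frac1{\kappa_i}.
\]
We use the linearized operator in the form
\[
\cL=\frac1{\alpha S}\,\partial_t-F^{ij}\nabla_i\nabla_j .
\]
If a function on $M_0\times[t_0,t_1]$ attains its maximum at a time $t>t_0$, then $\cL$ of it is nonnegative there. Pointwise computations are made in an orthonormal principal frame $e_1,\dots,e_n$. In this section the constants $C$, and those in $O(\cdot)$, depend only on $n$, $\alpha$, $\underline u$ and the metric on $\Omega_0$.

We recall from \cite{HP} that $\partial_tg=-2Sh$, $\partial_t\nu=\nabla S$ and
\begin{equation}\label{evol}
\partial_th^i_j=\nabla^i\nabla_jS+Sh^i_kh^k_j+S\bar R(\nu,e_i,\nu,e_j).
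\end{equation}
By the Codazzi equation, the tensor $E_{kij}=\nabla_kh_{ij}-\nabla_ih_{kj}$ is a component of $\bar R$. Hence
\begin{equation}\label{cod}
|E|\leqslant C,\qquad |\nabla_aE|\leqslant C(1+\kappa_a).
\end{equation}
Using the Codazzi equation twice, and commuting derivatives by the Gauss equation, we get for fixed $a$ and $i$
\begin{equation}\label{simons}
\nabla_a\nabla_ah_{ii}=\nabla_i\nabla_ih_{aa}+\kappa_a\kappa_i(\kappa_i-\kappa_a)+O(1+\kappa_a+\kappa_i).
\end{equation}

Since $\nabla_i\nabla_jS=\alpha S(\nabla_i\nabla_jF+\alpha\nabla_iF\nabla_jF)$, tracing \eqref{evol} with $F^{ij}$ gives
\begin{equation}\label{LF}
\cL F=\alpha\sum_i\frac{(\nabla_iF)^2}{\kappa_i}+\frac H\alpha+O(\cT),\qquad
\cL S=S\big(H+O(\cT)\big).
\end{equation}
We also have
\[
\nabla_a\nabla_aF=\sum_i\frac{\nabla_a\nabla_ah_{ii}}{\kappa_i}-\sum_{i,j}\frac{(\nabla_ah_{ij})^2}{\kappa_i\kappa_j}.
\]
Combining this with \eqref{evol} and \eqref{simons}, and noting that $\kappa_a\cT\geqslant1$, we obtain for fixed $a$
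\begin{equation}\label{Lh}
\cL h^a_a=\alpha(\nabla_aF)^2-\sum_{i,j}\frac{(\nabla_ah_{ij})^2}{\kappa_i\kappa_j}
+\kappa_aH+\Big(\frac1\alpha-n\Big)\kappa_a^2+O\big((1+\kappa_a)\cT\big).
\end{equation}

The first lemma is the counterpart of \cite[Lemma 2.1]{JTY}.

\begin{lemma}\label{barrier}
Let $\underline u$ be a subsolution. For suitable constants $\Lambda,C_0>0$, the function $\chi=C_0e^{\Lambda\underline u}$ satisfies $\bn^2\chi\geqslant\bar g$ in $\Omega_0$, and on $M_t$
\begin{equation}\label{Lchi}
\cL\chi\leqslant-\cT+C.
\end{equation}
\end{lemma}

\begin{proof}
We have $\bn^2e^{\Lambda\underline u}=\Lambda e^{\Lambda\underline u}(\bn^2\underline u+\Lambda\,d\underline u\otimes d\underline u)$. The unit vectors $\xi$ with $\bn^2\underline u(\xi,\xi)\leqslant0$ form a compact set, on which $d\underline u(\xi)\neq0$ by \eqref{sub}. So the Hessian is positive definite for large $\Lambda$, and we choose $C_0$ accordingly. On $M_t$ we have $\partial_t\chi=-S\chi_\nu$ and $\nabla_i\nabla_j\chi=\bn^2\chi(e_i,e_j)-h_{ij}\chi_\nu$. Therefore
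\[
\cL\chi=\Big(n-\frac1\alpha\Big)\chi_\nu-F^{ij}\bn^2\chi(e_i,e_j)\leqslant C-\cT.\qedhere
\]
\end{proof}

The barrier absorbs any error which is linear in $\cT$. We now look for curvature functions with errors of that size. For $0\leqslant m\leqslant n-1$ set
\[
Q_m=-\log(\kappa_{m+1}\cdots\kappa_n)=\log(\kappa_1\cdots\kappa_m)-F,\qquad H_m=\kappa_1+\dots+\kappa_m,
\]
with the convention $\kappa_0=\infty$.

\begin{lemma}\label{products}
Near any point $(x_0,t_0)$ there is a smooth function $Q\leqslant Q_m$, equal to $Q_m$ at $(x_0,t_0)$, such that at this point
\begin{equation}\label{LQ}
\cL Q\leqslant(mH-nH_m)-\frac1\alpha(H-H_m)+C(1+\kappa_m^{-2})\cT .
\end{equation}
Each of the first two terms on the right is nonpositive.
\end{lemma}

\begin{proof}
The indices $a,b$ run from $1$ to $m$, and $i,j$ from $1$ to $n$. Extend the principal frame at $(x_0,t_0)$ by parallel transport along the geodesics of $M_{t_0}$ issuing from $x_0$, and keep it independent of $t$. Define
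\[
G=\log\det\{h(e_a,e_b)\}-\log\det\{g(e_a,e_b)\},\qquad Q=G-F,
\]
with $G=0$ if $m=0$. By the interlacing of eigenvalues, $G\leqslant\log(\kappa_1\cdots\kappa_m)$, with equality at $(x_0,t_0)$. At this point
\[
\cL G=\sum_a\frac{\cL h^a_a}{\kappa_a}+\Sigma_2,\qquad
\Sigma_2=\sum_{i,a,b}\frac{(\nabla_ih_{ab})^2}{\kappa_i\kappa_a\kappa_b}.
\]
Hence \eqref{Lh} gives
\[
\cL G\leqslant\alpha\sum_a\frac{(\nabla_aF)^2}{\kappa_a}+\Sigma_2-\Sigma_1+mH+\Big(\frac1\alpha-n\Big)H_m+C(1+\kappa_m^{-1})\cT,
\]
where
\[
\Sigma_1=\sum_{a,i,j}\frac{(\nabla_ah_{ij})^2}{\kappa_a\kappa_i\kappa_j}.
\]

The terms whose three indices are all at most $m$ are the same in $\Sigma_1$ and $\Sigma_2$, so they cancel. We discard the terms of $\Sigma_1$ with both $i>m$ and $j>m$. By \eqref{cod} we have $(\nabla_ih_{ab})^2\leqslant2(\nabla_ah_{ib})^2+C$, and therefore
\[
\Sigma_2-\Sigma_1\leqslant\sum_{i>m}\sum_{a,b}\frac{(\nabla_ih_{ab})^2-2(\nabla_ah_{ib})^2}{\kappa_i\kappa_a\kappa_b}\leqslant C\kappa_m^{-2}\cT.
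\]

Now subtract the first equation of \eqref{LF}. Its gradient term dominates the gradient term in $\cL G$, and \eqref{LQ} follows. Finally, $H_m\leqslant H$ is clear, and $mH\leqslant nH_m$ because $\kappa_1,\dots,\kappa_m$ are the largest curvatures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
We show by induction on $m=0,\dots,n-1$ that $Q_m$ is bounded above on $M_0\times[0,T)$.

If $m\geqslant1$ and $Q_{m-1}$ is bounded above, then
\[
\kappa_m^{\,n-m+1}\geqslant\kappa_m\cdots\kappa_n=e^{-Q_{m-1}}
\]
gives a positive lower bound for $\kappa_m$. If $m=0$, then $\kappa_m^{-2}=0$. In either case \eqref{LQ} yields $\cL Q\leqslant C_m\cT$, where $C_m$ depends only on the quantities listed in the theorem.

Fix $t_1<T$ and consider the maximum of
\[
Q_m+(C_m+1)\chi
\]
over $M_0\times[0,t_1]$. If it is attained at $t=0$, it is bounded in terms of the least principal curvature of $M_0$. Otherwise $Q+(C_m+1)\chi$ has a local maximum at the same point, and \eqref{Lchi} gives
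\[
0\leqslant-\cT+C(C_m+1).
\]
All the radii $1/\kappa_i$ are then bounded at this point, so $Q_m$ is bounded above there. The bound does not depend on $t_1$, which completes the induction. Since $Q_{n-1}=-\log\kappa_n$, we obtain \eqref{main}.
\end{proof}

\begin{remark}
The comparison of $\Sigma_1$ with $\Sigma_2$ for $m=1$ is that of the Pogorelov estimate in \cite{TW}. Strictly convex ambient functions were used by Gerhardt \cite{Gerhardt} to bound the largest principal curvature in problems of prescribed curvature, where $K$ is controlled from both sides. Here $K$ becomes unbounded, and no upper bound for it is used. The term $-F$ in $Q_m$ also removes the gradient term in \eqref{Lh}, which reflects the failure of concavity of $K^\alpha$ for $\alpha>1/n$.
\end{remark}

\section{Speed estimates and contraction}

Until the last paragraphs of this section we assume that $\Omega_0$ carries a subsolution. Constants may now depend on the solution, but not on $t$. By Theorem \ref{Th1},
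\begin{equation}\label{Tbd}
\cT\leqslant C,\qquad S\geqslant c_0^{n\alpha}.
\end{equation}
The set $\Omega_T$ is nonempty, compact and connected, and it lies in the interior of every $\Omega_t$ with $t<T$. The distance from one of its points to $M_t$ decreases at rate at least $c_0^{n\alpha}$. Hence $T<\infty$.

\begin{lemma}\label{convex}
There are $r_0,c_1>0$ with the following property. Let $x_0\in\Omega_T$ and use normal coordinates centred at $x_0$. Then, for $0\leqslant t\leqslant T$, the set $\Omega_t\cap B_{r_0}$ is convex in the Euclidean sense. If $y,z\in\Omega_t\cap B_{r_0/2}$, then this set contains a Euclidean ball of radius $c_1|y-z|^2$.
\end{lemma}

\begin{proof}
It suffices to treat $t<T$. We first claim that a smooth arc in $\Omega_0$, with geodesic curvature less than $c_0$ and with endpoints in $\Omega_t$, lies in $\Omega_t$. If not, let $s<t$ be the last time at which it lies in $\Omega_s$. The arc then touches $M_s$ from inside at a point other than its endpoints. Its curvature there is at least $c_0$ by \eqref{main}, a contradiction.

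The Christoffel symbols in $B_{r_0}$ are $O(r_0)$. So we can choose $r_0$ so small that $B_{r_0}\subset\Omega_0$, and that arcs in $B_{r_0}$ of Euclidean curvature at most $c_0/4$ have geodesic curvature less than $c_0$. Applied to straight segments, the claim gives convexity. If $c_0r_0\leqslant1$, it also applies to the parabolic arcs
\[
y+\lambda(z-y)+\lambda(1-\lambda)\zeta,\qquad 0\leqslant\lambda\leqslant1,\quad \zeta\perp z-y,\quad|\zeta|\leqslant\frac{c_0}8|y-z|^2 .
\]
Their midpoints fill a disc of radius $c_0|y-z|^2/32$ orthogonal to $z-y$. The convex hull of this disc and the points $y,z$ contains the required ball.
\end{proof}

To bound the speed we follow Tso \cite{Tso}, with a vector field in place of the position vector. Let $Y$ be a smooth vector field on $N$, and put $w=\bar g(Y,\nu)$. Differentiating twice along $M_t$, and writing $Y^k=\bar g(Y,e_k)$, we find
\[
\begin{split}
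\nabla_j\nabla_iw={}&\bar g(\bn^2_{e_j,e_i}Y,\nu)-h_{ij}\,\bar g(\bn_\nu Y,\nu)
+h_{jk}\,\bar g(\bn_{e_i}Y,e_k)\\
&+h_{ik}\,\bar g(\bn_{e_j}Y,e_k)+Y^k\nabla_jh_{ik}-h_{ik}h_{kj}w .
\end{split}
\]
Also $\partial_tw=-S\,\bar g(\bn_\nu Y,\nu)+\alpha SY^k\nabla_kF$. By \eqref{cod} and \eqref{Tbd},
\begin{equation}\label{Lw}
\cL w=Hw+\Big(n-\frac1\alpha\Big)\bar g(\bn_\nu Y,\nu)-2\sum_i\bar g(\bn_{e_i}Y,e_i)+O\big(|Y|+|\bn^2Y|\big).
\end{equation}

We also need the usual interior regularity for \eqref{graph}. Suppose that $v$ and $Dv$ are bounded, and that the principal curvatures lie between two positive constants. Then $v_t$ solves a linear uniformly parabolic equation with bounded coefficients, so it is H\"older continuous by the Krylov-Safonov theorem. On each time slice, \eqref{graph} is then a concave uniformly elliptic equation with H\"older data, and \cite{C89} gives a $C^{2,\gamma}$ estimate in space. Interpolation gives H\"older continuity of $D^2v$ in time, and Schauder theory bounds all higher derivatives.

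\begin{proof}[Proof of Theorem \ref{Th2}]
We first show that (i) implies (ii). Suppose that $\Omega_T$ is not a point, and let $x_0\in\partial\Omega_T$. Since $\Omega_T$ is connected, it has another point in $B_{r_0/2}$. By Lemma \ref{convex}, the convex sets $\Omega_t\cap B_{r_0}$ therefore contain a common ball, with centre $o$ say. Consequently the coordinate vector field $x-o$ has normal component bounded below by a positive constant on $M_t\cap B_{r_0}$, uniformly in $t$.

As $t\to T$, the hypersurface $M_t$ enters every neighbourhood of $\partial\Omega_T$. A partition of unity thus gives a vector field $Y$, and constants $\delta>0$ and $t_0<T$, such that $w\geqslant2\delta$ on $M_t$ for $t_0\leqslant t<T$.

Suppose that the maximum of $S/(w-\delta)$ over $M_0\times[t_0,t_1]$, where $t_1<T$, is attained after time $t_0$. At that point $\nabla\log S=\nabla\log(w-\delta)$, so \eqref{LF} and \eqref{Lw} give
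\[
0\leqslant\frac{\cL S}S-\frac{\cL w}{w-\delta}\leqslant-\frac{\delta H}{w-\delta}+C .
\]
Hence $H$ is bounded at that point, and so is $S\leqslant(H/n)^{n\alpha}$. It follows that $K$ is bounded on $[0,T)$. Together with \eqref{main}, this bounds every principal curvature from above.

Near each point of $\partial\Omega_T$, the hypersurface $M_t$ bounds a convex set containing a fixed ball. It is therefore a single graph over a fixed domain, with bounded gradient. By the regularity recalled above, $M_t$ converges smoothly to $\partial\Omega_T$, which is embedded and strictly convex. The flow then continues beyond $T$, a contradiction. This proves (ii).

Clearly (ii) implies (iii). Now assume (iii), without assuming (i), and let $x_*$ be the limit point. Since the speed is positive, the function $\tau$ which equals $t$ on $M_t$ is smooth on $\Omega_0\setminus\{x_*\}$ and has no critical points. The function $-\tau$ satisfies \eqref{sub} there.

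Choose $t_1<t_2<t_3<T$ such that $\Omega_{t_1}$ lies in an open ball about $x_*$ on which $q=\operatorname{dist}(\cdot,x_*)^2$ is smooth with positive definite Hessian. As in Lemma \ref{barrier}, $f=e^{-\Lambda\tau}$ has positive definite Hessian on $\{\tau\leqslant t_3\}$ for large $\Lambda$. Let $\Theta$ be a smooth convex function which vanishes on $(-\infty,e^{-\Lambda t_2}]$ and has positive derivative elsewhere. Then $\Theta(f)$ extends by zero to a smooth convex function on $\Omega_0$, with positive definite Hessian on $\{\tau\leqslant t_1\}$. Let $\eta$ be a cutoff function supported in the ball and equal to $1$ near $\Omega_{t_1}$. For small $\epsilon>0$, the function $\Theta(f)+\epsilon\eta q$ has positive definite Hessian on $\Omega_0$. This proves (i).
\end{proof}

\section{Asymptotic shape and some applications}

We now prove Theorem \ref{Th3}, by treating the flow near $x_*$ as a perturbation of the Euclidean flow. The use of an almost monotone entropy for this purpose is due to Chen and Huang \cite{CH} in space forms. It is Theorem \ref{Th1} that makes the perturbation small in a general manifold.

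We first state the Euclidean results to be used. Let $\Omega\subset\mathbb R^{n+1}$ be a compact convex set with nonempty interior. Let $u_z$ be its support function with respect to $z\in\Omega$, and let $d\theta$ be the standard measure on $\mathbb S^n$. Put
\[
\cE(\Omega,z)=\frac\alpha{\alpha-1}\log\Big(\frac1{|\mathbb S^n|}\int u_z^{1-1/\alpha}d\theta\Big),\qquad
\cE(\Omega)=\sup_{z\in\Omega}\cE(\Omega,z),
\]
where $\cE(\Omega,z)$ is the mean value of $\log u_z$ if $\alpha=1$. Let $B$ be the unit ball, and let $\alpha>1/(n+2)$.
\begin{itemize}
\item[(E1)] The supremum is attained at a unique point, the entropy point, and this point lies in the interior of $\Omega$.
\item[(E2)] If $|\Omega|=|B|$, then $\cE(\Omega)\geqslant0$, with equality only for balls. Moreover, the diameter of $\Omega$ is bounded in terms of $n$, $\alpha$ and an upper bound for $\cE(\Omega)$.
\item[(E3)] If $0$ is an interior point of $\Omega$, and the surface area measure of $\Omega$ is a constant multiple of $u_0^{-1/\alpha}d\theta$, then $\Omega$ is a ball centred at $0$.
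\end{itemize}
For (E1) and (E2) see \cite[Section 2]{GN} and \cite[Section 2]{AGN}. In (E3) the density is positive and Lipschitz, so $\partial\Omega$ is smooth and strictly convex by the regularity theory of the Minkowski problem \cite{C90a,C90b}. It is then a soliton, and hence a sphere by \cite{BCD}.

\begin{proof}[Proof of Theorem \ref{Th3}]
We work in normal coordinates at $x_*$, with $t$ close to $T$. By Lemma \ref{convex}, $\Omega_t$ is a Euclidean convex body containing the origin. Its Euclidean diameter $d$ and volume $V$ satisfy
\begin{equation}\label{dV}
V\geqslant c\,d^{2(n+1)}.
\end{equation}

\emph{Step 1. Comparison with the Euclidean flow.}
On $\Omega_t$ the metric is $\delta_{ij}+O(d^2)$ and the Christoffel symbols are $O(d)$. So the Euclidean second fundamental form of $M_t$ is $h^0=(1+O(d^2))h+O(d)$. By \eqref{main} this gives
\[
(1-Cd)h\leqslant h^0\leqslant(1+Cd)h .
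\]
Let $K_0$ be the Euclidean Gauss curvature. The Euclidean normal speed is $(1+O(d^2))S$, so the support function with respect to any fixed point satisfies
\begin{equation}\label{supp}
\partial_tu=-\psi K_0^\alpha,\qquad|\psi-1|\leqslant Cd .
\end{equation}

\emph{Step 2. Convergence to a ball, up to translation.}
Let $z(t)$ be the entropy point of $\Omega_t$ and write $u=u_{z(t)}$. The point $z(t)$ is a nondegenerate maximum of $\cE(\Omega_t,\cdot)$. So it depends smoothly on $t$, and its motion does not contribute to the derivative of $\cE(\Omega_t)$.

Let $\sigma$ and $\mu$ be the probability measures on $\mathbb S^n$ proportional to $uK_0^{-1}d\theta$ and to $u^{1-1/\alpha}d\theta$, and put $\phi=d\mu/d\sigma$. Then $K_0^\alpha/u=a\phi^\alpha$, where $a=a(t)>0$. Define $s$ by $V=|B|e^{-(n+1)s}$. From \eqref{supp},
\[
\frac{d}{dt}\cE(\Omega_t)=-a\int\psi\phi^{1+\alpha}d\sigma,\qquad
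\frac{ds}{dt}=a\int\psi\phi^\alpha d\sigma .
\]
Let $\|\phi\|$ denote the norm in $L^{1+\alpha}(\sigma)$. H\"older's inequality gives $\|\phi\|\geqslant1$ and $\int\phi^\alpha d\sigma\leqslant\|\phi\|^\alpha$. The body $e^s\Omega_t$ has volume $|B|$ and entropy $\tilde\cE=\cE(\Omega_t)+s$, and we obtain
\[
\frac{d\tilde\cE}{ds}\leqslant1-(1-Cd)\|\phi\|\leqslant Ce^{-s/2}-\frac12\big(\|\phi\|-1\big),
\]
since $d\leqslant Ce^{-s/2}$ by \eqref{dV}. As $\tilde\cE\geqslant0$, it follows that $\tilde\cE$ has a finite limit as $s\to\infty$, and that $\|\phi\|-1$ is integrable in $s$.

By (E2), for any sequence $t_j\to T$ a subsequence of the bodies
\[
\Omega^j=e^{s(t_j)}\big(\Omega_{t_j}-z(t_j)\big)
\]
converges in the Hausdorff metric to a convex body $\Omega$ of volume $|B|$. For an interior point $z$ of $\Omega$,
\[
\cE(\Omega,z)=\lim\cE(\Omega^j,z)\leqslant\lim\cE(\Omega^j,0)\leqslant\cE(\Omega,0).
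\]
The last inequality holds by continuity if $\alpha>1$, and by Fatou's lemma if $\alpha\leqslant1$. By (E1), the origin is the entropy point of $\Omega$ and is interior. The support functions therefore converge uniformly to a positive limit, and $\cE(\Omega)=\lim\tilde\cE$.

Now choose the sequence so that $\|\phi\|\to1$. Since $\int\phi\,d\sigma=1$,
\[
\int\big\{\phi^{1+\alpha}-1-(1+\alpha)(\phi-1)\big\}d\sigma\to0 .
\]
The integrand is at least $c\min\{(\phi-1)^2,|\phi-1|\}$, so $\mu-\sigma\to0$ in total variation. Surface area measures converge weakly under Hausdorff convergence. Hence the limit $\Omega$ satisfies the hypothesis of (E3), and $\Omega=B$. This shows that $\lim\tilde\cE=0$. By the equality case of (E2), the limit along every sequence is then $B$.

\emph{Step 3. The centre and the radius.}
Fix a small $\epsilon>0$. Take $t$ close to $T$, and put $z=z(t)$ and $r=e^{-s(t)}$. By Step 2 we have $|u_z-r|\leqslant\epsilon r$ at time $t$, and we may assume $|\psi-1|\leqslant\epsilon$ at all later times. At a maximum of $u_z$ we have $K_0\geqslant u_z^{-n}$, and at a positive minimum $K_0\leqslant u_z^{-n}$. Thus \eqref{supp} gives, at times $t'\in[t,T)$,
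\begin{align*}
(\max u_z)^\beta&\leqslant(1+\epsilon)^\beta r^\beta-(1-\epsilon)\beta(t'-t),\\
(\min u_z)^\beta&\geqslant(1-\epsilon)^\beta r^\beta-(1+\epsilon)\beta(t'-t),
\end{align*}
the second inequality holding as long as its right side is positive.

As $t'\to T$ the bodies shrink to the origin. The two inequalities therefore force $\beta(T-t)=(1+O(\epsilon))r^\beta$. Since $\max u_z\to|z|$, the first one then gives $|z|^\beta\leqslant C\epsilon r^\beta$. We conclude that $\Omega_t/\rho(t)\to B$ in the Hausdorff metric.

\emph{Step 4. Smooth convergence.}
Let $Y$ be the position vector field of the normal coordinates. On $M_t$ we have $\bn Y=I+O(\rho^2)$ and $|Y|+|\bn^2Y|=O(\rho)$. Put
\[
\hat w=w/\rho,\qquad\hat S=\rho^{n\alpha}S,\qquad\hat\kappa_i=\rho\kappa_i,\qquad\hat H=\rho H .
\]
By Step 3, $\hat w\to1$ uniformly. We start at a time after which $3/4\leqslant\hat w\leqslant2$. Since $\rho\,\cL\log\rho=-1/(\alpha\hat S)$, equations \eqref{LF}, \eqref{Tbd} and \eqref{Lw} give
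\begin{align*}
\rho\,\cL\hat S&=\hat S\big(\hat H+O(\rho)\big)-n,\\
\rho\,\cL\hat w&=\hat H\hat w-n-\frac1\alpha+\frac{\hat w}{\alpha\hat S}+O(\rho).
\end{align*}
We apply the maximum principle three times, considering only extrema attained after the starting time.

First, at a maximum of $\hat S/(\hat w-\frac12)$ we obtain $0\leqslant-\hat H/(2\hat w-1)+C$. Hence $\hat S\leqslant C$.

Second, as in \cite{GN}, we use a power of the support function to bound the speed from below. Since $\cL\log f\geqslant\cL f/f$ for positive $f$, at a minimum of $\log\hat S+\beta\log\hat w$ we obtain
\[
0\geqslant\Big(\frac\beta\alpha-n\Big)\frac1{\hat S}-C=\frac1{\alpha\hat S}-C .
\]
Hence $\hat S\geqslant c$.

Third, we use Lemma \ref{products} with $m=1$. The first two terms on the right of \eqref{LQ} have sum
\[
\Big(1-\frac1\alpha\Big)(H-\kappa_1)-(n-1)\kappa_1\leqslant-(n-1)\min\Big\{1,\frac1\alpha\Big\}\kappa_1,
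\]
and the last term is bounded by Theorem \ref{Th1}. So at a maximum of
\[
Q_1-(n-1)\log\rho=\log\big(\hat\kappa_1/\hat S^{1/\alpha}\big)
\]
we obtain $0\leqslant-c\hat\kappa_1+(n-1)/(\alpha\hat S)+C$. Hence $\hat\kappa_1\leqslant C$.

These three bounds show that $c\leqslant\hat\kappa_i\leqslant C$ for all $i$. After parabolic rescaling, $M_t$ solves \eqref{flow} in metrics which converge smoothly to the Euclidean metric. The interior estimates recalled in Section 3 then bound all derivatives of the rescaled hypersurfaces. With Step 3, this proves smooth convergence to the unit sphere.
\end{proof}

We end with conditions under which a subsolution exists automatically.

\begin{theorem}\label{Th4}
Let $\Omega_0$ have strictly convex boundary, and suppose that one of the following holds.
\begin{itemize}
\item[(a)] $N$ is complete and simply connected, with nonpositive sectional curvature.
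\item[(b)] The sectional curvature is nonnegative on $\Omega_0$.
\item[(c)] For some $\lambda>0$, the sectional curvature is at least $-\lambda^2$ on $\Omega_0$, and the principal curvatures of $M_0$ are at least $\lambda$.
\end{itemize}
Then the flow \eqref{flow} contracts to a point for every $\alpha>0$. The point is round, in the sense of Theorem \ref{Th3}, if $\alpha>1/(n+2)$.
\end{theorem}

\begin{proof}
In case (a), the squared distance from a point is a subsolution. For (b) and (c) we use \cite[Lemma 2.1]{PSUZ}. It states that a compact oriented manifold with strictly convex boundary carries a smooth function with positive definite Hessian in each of two cases. The first is that its sectional curvature is nonnegative. The second is that its sectional curvature is at least $-\lambda^2$ and the principal curvatures of the boundary exceed $\lambda\tanh(\lambda R)$, where $R$ is the inradius. If $\Omega_0$ is not orientable, we apply this to the orientable double cover and average over the covering involution. Theorems \ref{Th2} and \ref{Th3} now apply.
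\end{proof}

\begin{remark}
Cases (a) and (b) include the space forms treated in \cite{CH}. Case (c) is the type of hypothesis used by Andrews \cite{A94} for speeds of harmonic mean type. Some hypothesis is needed. A thin tube about a simple closed geodesic in a hyperbolic manifold has strictly convex boundary, but it carries no subsolution, since the function $\chi$ of Lemma \ref{barrier} would be strictly convex along the geodesic. We do not describe the limit of the flow when no subsolution exists.
\end{remark}

\begin{remark}
By Lemma \ref{barrier}, condition (i) of Theorem \ref{Th2} is equivalent to the existence of a function with positive definite Hessian. This is the foliation condition used in the inversion of the geodesic ray transform \cite{UV,PSUZ}. On surfaces, such functions were constructed from the curve shortening flow in \cite{BGL}. Theorem \ref{Th2} shows that in every higher dimension the Gauss curvature flow produces a strictly convex foliation whenever such a function exists.
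\end{remark}

\end{document}
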